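\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\title{Polynomial-time approximate counting of near-critical self-avoiding walks and self-avoiding polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show, for each fixed $d\ge2$ and with no unproved hypothesis, that the connective constant $\mu$ of $\Z^d$ can be computed to within $\eps$ in randomized time polynomial in $1/\eps$. Self-avoiding walks at fugacity $z<1/\mu$ can be sampled, and their generating function approximated, in time polynomial in $1/(\mu^{-1}-z)$. Self-avoiding polygons at any given spatial scale can be sampled in polynomial time at the critical fugacity itself.
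\end{abstract}

\section{Introduction}
Let $c_n$ be the number of $n$-step self-avoiding walks (SAWs) from the origin of $\Z^d$, and let $p_n$ be the number of $n$-step self-avoiding polygons (SAPs) up to translation. The connective constant is $\mu=\lim c_n^{1/n}$. The generating function $\chi(z)=\sum c_nz^n$ diverges at the critical fugacity $z_c=1/\mu$. The book \cite{MS} is a general reference.

Both $c_n$ and $p_n$ are expected to equal $\mu^n$ times a power of $n$, asymptotically. For $d=2,3,4$, the known upper bounds on $c_n/\mu^n$ are only stretched exponentials \cite{HW,Kesten64,Lu}. These counts are computed mainly in order to learn $\mu$ and the behavior of the model near $z_c$.

Zbarsky \cite{Zb} computes $c_n$ and $p_n$ exactly in time $\exp(n^{1-1/d+o(1)})$. Together with the bound of \cite{HW}, this determines $\mu$ to within $\eps$ in time exponential in a power of $1/\eps$. Monte Carlo methods, such as that of Berretti and Sokal \cite{BS}, are much faster in practice. The closest rigorous result to ours is due to Randall and Sinclair \cite{RS}, who sample and approximately count SAWs in polynomial time provided that $c_jc_k/c_{j+k}$ is polynomially bounded. That hypothesis holds for $d\ge5$ \cite{HS}. To our knowledge, no unconditional polynomial-time algorithm was known for any of the following problems when $d=2,3,4$.

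Fix $d\ge2$. Our algorithms are randomized, and their numerical outputs are correct with probability at least $3/4$. To \emph{sample} a distribution means to do so within total variation distance $\eps$.

\begin{theorem}\label{t:mu}
The constant $\mu$ can be computed to within $\eps$ in time polynomial in $1/\eps$.
\end{theorem}

\begin{theorem}\label{t:walk}
Given $N\ge2$ and a rational $z$ with $1/(4d)\le z\le(1-1/N)z_c$, one can compute $\chi(z)$ within a factor $1\pm\eps$ and sample a SAW $\omega$ with probability $z^{|\omega|}/\chi(z)$. The time is polynomial in $N$, $1/\eps$ and the bit length of $z$.
\end{theorem}

\begin{theorem}\label{t:poly}
In time polynomial in $L$ and $1/\eps$, one can sample a SAP $P$ of diameter in $[L,2L]$ with probability proportional to $\mu^{-|P|}$, and compute the normalizing constant within a factor $1\pm\eps$. In time polynomial in $n$ and $1/\eps$, one can compute $p_n$ to within $\eps\mu^n$.
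\end{theorem}

For walks of one prescribed length we get the following. Put $z_N=e^{-1/N}z_c$ and $\rho_n=\min_{2\le N\le n}\chi(z_N)/(c_nz_N^n)$.

\begin{corollary}\label{c:length}
With probability at least $3/4$, in time polynomial in $n$, $1/\eps$ and $\rho_n$, one can compute $c_n$ within a factor $1\pm\eps$ and sample a uniform $n$-step SAW. Moreover, $\rho_n=O(n^2)$ for infinitely many $n$.
\end{corollary}

If $c_n/\mu^n$ is polynomially bounded, then so is $\rho_n$. We do not prove that $\rho_n$ is polynomial for every $n$.

In Section~\ref{s:thin}, we show that long thin polygons are plentiful at $z_c$. In Section~\ref{s:cells}, we use them to build regions, called cells, in which any two points can be joined at polynomial cost. In Section~\ref{s:poly}, we sample the walks that can be closed up through empty cells, and deduce Theorems~\ref{t:mu} and~\ref{t:poly}. In Section~\ref{s:walk}, we assemble arbitrary SAWs from such pieces. Section~\ref{s:opt} discusses limitations.

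Several tools are borrowed. The cutting in Lemma~\ref{l:cut} resembles the zigzag decomposition of \cite{DH}. Making a polygon from two bridges is classical \cite[Section 3.2]{MS}, and doubling by reflection is used in \cite{DKY}. The replication argument in Proposition~\ref{p:sampler} comes from OpenAI's approximation scheme for perfect matchings \cite{OAI}; see also \cite{LM}. Learning the weights of a chain from its own samples follows \cite{RS,JSV}.

\section{Thin polygons}\label{s:thin}
A walk is a word in the unit steps. Juxtaposition is concatenation, and $o$ is the empty word. Walks and polygons are taken up to translation until we place them. Throughout, $1/(4d)\le z\le z_c$. A walk or polygon $\gamma$ has weight $w(\gamma)=z^{|\gamma|}$, and the weight of a family is the sum of the weights of its members. The letter $C$ denotes constants that depend only on $d$ and may change from line to line.

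The \emph{extent} in a direction is the range of that coordinate, and the \emph{diameter} is the largest extent. A \emph{bridge} in direction $e$ is a SAW whose $e$-coordinate is minimal at its start and maximal at its end. Its extent in that direction is its \emph{span}. We use these classical facts \cite[Chapters 3 and 4]{MS}:
\begin{enumerate}
\item[(a)] $\mu^n\le c_n\le e^{C\sqrt n}\mu^n$ and $p_n\le(d-1)\mu^n$.
\item[(b)] The bridges of given direction and span have weight at most $\mu$. (Prepend a step and use Kesten's relation that irreducible bridges have total weight $1$ at $z_c$.)
\item[(c)] The SAWs of extent less than $t$ in a given direction have finite weight $C_t$. (The Hammersley--Welsh decomposition cuts each into $O(t)$ bridges.)
\end{enumerate}
For a SAW of diameter $O(L)$, there are only $L^{O(1)}$ ways to choose a bounded number of cut points, and only $L^{O(1)}$ possible displacements. We absorb such factors without comment.

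Fix an axis and $t\ge1$. A \emph{block} is a bridge along this axis of span in $[t,6t]$, followed by a possibly empty bridge in the opposite direction of span less than $t$.

\begin{lemma}\label{l:cut}
Every SAW consists of a first piece, a sequence of blocks, and a last piece, where the first and last pieces have extent less than $t$ along the axis. For a bridge along the axis of span at least $t$, these two pieces can be taken empty.
\end{lemma}
\begin{proof}
Call the coordinate height. Run until the extent first equals $t$, say on an upward step, and cut at the earliest lowest point so far. Continue until the walk is $t$ below its maximum since the cut, or ends, and cut at the latest such maximum. Repeat with up and down exchanged. Between the cuts we get bridges of span at least $t$ that never backtrack by $t$. The end pieces are as claimed.

Suppose one of these bridges ascends from height $0$ and has span more than $6t$. Let $v$ be a lowest point from its first visit to height $3t$ onwards, and let $u$ be a highest point up to $v$. Cutting at $u$ and $v$ gives a bridge of span in $[3t,4t)$, a descending bridge of span less than $t$, and a bridge of span more than $3t$. Repeat on the last of these.
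\end{proof}

Let $\beta_t$ be the weight of the $e_1$-bridges of span in $[t,6t]$. By (b), the blocks have weight at most $2\mu t\beta_t$. Let $\T_s$ be the set of SAPs whose extent is in $[s,2s]$ in the first direction and at most $s/(10d)$ in the others.

\begin{lemma}\label{l:thin}
There are constants $C_0,C_1$ and a power of two $s_0$ such that, for $s\ge s_0$ and $t=\lfloor s/C_1\rfloor$, we have $w(\T_s)\ge(\beta_t/s^2)^C$. At $z=z_c$ we have $w(\T_s)\ge s^{-C_0}$.
\end{lemma}
\begin{proof}
Since $\chi(z_c)=\infty$, Lemma~\ref{l:cut} and (c) give $2\mu t\beta_t\ge1$ at $z_c$. So it suffices to prove the first claim. Take $C_1\ge6\mu$, so that $\beta_t/s^2\le1/s$.

We first find, by induction on $j$, a family of bridges in one direction $e_i$ with $i\le j$, with spans in $[t,6t]$, extents at most $Ct$ in directions $1,\dots,j$, and weight $\vartheta\ge(\beta_t/s^2)^C$. The case $j=1$ is trivial. If half the weight has extent at most $6t$ in direction $j+1$, keep that half.

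Otherwise concatenate $m$ members of the other half, each preceded by a step $e_i$. The result is self-avoiding and arises in at most $(6t)^m$ ways. Apply Lemma~\ref{l:cut} in direction $j+1$. No piece contains a whole member. Hence there are at least $m-1$ blocks, and each has extent at most $2Ct+3$ in directions $1,\dots,j$. Let $\beta'$ be the weight of the $e_{j+1}$-bridges with span in $[t,6t]$ and with these bounds on their extents. Then
\[
\Big(\frac{z\vartheta}{12t}\Big)^m\le C_t^2\sum_{k\ge m-1}(2\mu t\beta')^k .
\]
Letting $m\to\infty$ gives $2\mu t\beta'\ge\min(1,z\vartheta/12t)$, which completes the induction.

By symmetry we now have $e_1$-bridges of diameter at most $Ct$. Fix their displacement $(T,y)$. The displacement $(T,-y)$ has the same weight. Concatenate a bounded even number of them, alternating the two displacements and putting a step $e_1$ before each. This gives walks from $0$ to $Me_1$, for one $M\in[s,s+12t+2]$, whose periodic extensions are self-avoiding. Restart such a walk at a vertex with least second coordinate and follow it for one period. The result runs from $0$ to $Me_1$ in the half-space $x_2\ge0$.

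Take two of these, reflect one in $x_2=0$, translate the other by $e_2$, and join them by two edges. For large $C_1$ and $s_0$, this polygon is in $\T_s$. Each operation loses only a power of $s$ or raises the weight to a bounded power.
\end{proof}

\section{Cells}\label{s:cells}
We need regions that behave like empty balls, except that even their boundary points can be reached at polynomial cost. We do not know this for any explicit shape, so we will learn the shape from sampled polygons.

Fix integers $Q\ge L\ge2s_0$. A \emph{scale} is a power of two that is at least $s_0$. We assume
\begin{equation}\tag{H}
w(\T_s)\ge1/Q\quad\text{for every scale }s\le L/4.
\end{equation}
A family is \emph{heavy} if its weight is at least $Q^{-C}$. If a heavy family of polygons has two distinct marked vertices, then the arcs between the marks form a heavy family, because a polygon is determined by its two arcs.

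A \emph{route of gauge $h$} is a polygonal line with lattice vertices and at most $C$ axis-parallel segments, each of length between $h$ and $Ch$. Consecutive segments are perpendicular, and all other pairs are at $\ell^\infty$ distance at least $h$.

\begin{lemma}\label{l:route}
For $240s_0\le h\le L$, the ends of a route of gauge $h$ are joined by a heavy family of SAWs that stay within $\ell^\infty$ distance $h/10$ of it. Within distance $h/2$ of either end, these walks lie strictly on the route's side of the perpendicular hyperplane through that end, except at the end itself.
\end{lemma}
\begin{proof}
Take a scale $s\in(h/60,h/30]$.

\emph{Straight pieces.} Choose a heavy subfamily of $\T_{s/4}$ with a common first extent $\ell$, and let $\ell\le T\le2\ell$. Place two members so that their first coordinates fill $[0,\ell]$ and $[T-\ell,T]$. Line up two of their vertices with first coordinate $\ell$ along $e_2$, far apart, and push the polygons together until an edge joins them. A polygon has at least two vertices on each extreme level. We may therefore mark a lowest vertex of the first polygon and a highest vertex of the second, both off the joining edge. The figure is the union of two bridges of span $T$ between the marks. Hence these bridges are heavy.

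Fix their displacement $(T,y)$. Concatenate a step $e_1$, such a bridge, a step $e_1$, a bridge of displacement $(T,-y)$, and one to three more steps $e_1$. This realizes $ae_1$ for every $a\in[2\ell+3,4\ell+5]$. Concatenating again realizes $ae_1$ for every $a\in[2\ell+3,Ch]$. These heavy families stay within $s/4$ of the axis, and their interior vertices have $0<x_1<a$.

\emph{Elbows.} In a member of $\T_s$, take an arc from a vertex minimizing $x_1$ to one maximizing $x_1+x_2$, and add a step $e_1$ at each end. Start it at $0$ and fix its endpoint, which lies on a hyperplane $x_1+x_2=c$ with $s/2<c\le3s$. Follow it by a second such walk, reflected in this hyperplane and reversed. This is a heavy family from $0$ to $c(e_1+e_2)$. It stays within $3s$ of the corner $ce_1$, and its interior vertices have $x_1>0$ and $x_2<c$.

Put an elbow at each corner of the route and straight pieces in between. At a corner, in the coordinates above, the incoming piece has $x_1\le0$ and $x_2\le s/4$, while the outgoing piece has $x_2\ge c$. So these two and the elbow meet only at their endpoints. All other pairs of pieces are far apart.
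\end{proof}

Place each member of $\T_s$ in a fixed way in $B=[0,2s]^d\cap\Z^d$, and let $\nu$ be the law proportional to $w$ on these placed polygons $P$. A nonempty $S\subseteq B$ is \emph{covered} if $\nu(x\in P\subseteq S)\ge1/(4|B|)$ for every $x\in S$.

\begin{lemma}\label{l:core}
A connected covered set can be computed, with failure probability $\delta$, from $\operatorname{poly}(s,\log(1/\delta))$ independent samples whose law is within $1/(8|B|)$ of $\nu$ in total variation.
\end{lemma}
\begin{proof}
Let $\hat\nu$ be the empirical law. Start with $S=B$, and delete points $x$ with $\hat\nu(x\in P\subseteq S)<1/(2|B|)$ as long as there are any. Each deletion lowers $\hat\nu(P\subseteq S)$ by less than $1/(2|B|)$, so the final set is nonempty. Output one of its components. By Hoeffding's inequality and a union bound, $\hat\nu$ is within $1/(4|B|)$ of $\nu$ on all $|B|2^{|B|}$ relevant events.
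\end{proof}

Fix such a set for each scale $s\le L/4$. Let $S_{s,i}$ be its image under the exchange of axes $1$ and $i$, translated to contain $0$. Write $|x|$ for the $\ell^1$ norm, $D_R$ for the lattice $\ell^1$ ball, and $\oplus$ for Minkowski sum. With $\lambda=1/(100d^3)$, put
\[
K_R=D_R\oplus\bigoplus_{s\le\lambda R}\ \bigoplus_{i=1}^dS_{s,i}\quad(0\le R\le2dL),\qquad K=K_{2dL}.
\]
Then $K_{R+1}=K_R\oplus E_R$, where $E_R$ is the sum of $D_1$ and the new summands, if any. The set $E_R$ is connected and contains $0$.

A \emph{cell} is a translate of $K_R\oplus\Gamma$, where $R<2dL$ and $\Gamma$ is a nonempty connected subset of $E_R$. Single points and translates of $K$ are cells. Every cell is connected and lies in a translate of $K$. For $R\ge20d$, adding up radii gives
\begin{equation}\label{e:cell}
K_R\oplus\Gamma=D_R\oplus A,\qquad A\subseteq D_{R/(10d)}.
\end{equation}

\begin{lemma}\label{l:hit}
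Suppose a cell $F$ meets a set $O$, and $p\in F\setminus O$. Then some cell $F'\subseteq F\setminus O$ contains both $p$ and a neighbor of a point of $O$.
\end{lemma}
\begin{proof}
Let $F=K_R\oplus\Gamma$ and $p\in K_R+y$ with $y\in\Gamma$. If $K_R+y$ meets $O$, it is a cell of index $R-1$, and we use induction. Otherwise let $\Gamma'$ be the component of $y$ in $\{x\in\Gamma:(K_R+x)\cap O=\emptyset\}$. It is a proper subset of the connected set $\Gamma$, so $F'=K_R\oplus\Gamma'$ works.
\end{proof}

\begin{lemma}\label{l:two}
There is a constant $r_0$ such that any two points $p,p'$ of a cell $F$ with $r=|p-p'|\ge r_0$ are joined by a heavy family of SAWs in $F$.
\end{lemma}
\begin{proof}
Write $F$ as in \eqref{e:cell}, so $r\le3R$. Take a scale $s\in(\lambda r/6,\lambda r/3]$. Then $s\le\lambda R$ and $r\ge2400s$. The \emph{depth} of $x\in\mathbb R^d$ is $\max_{a\in A}(R-|x-a|)$. It is $1$-Lipschitz, and the lattice points of nonnegative depth form $F$.

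\emph{Leaving the endpoints.} Let $|p_i|$ be the largest coordinate of $p$, say with $p_i\ge0$, and put $e=-e_i$. Write $p=a+\delta$ with $a\in A$ and $\delta\in D_R$. Since $S_{s,i}$ is a summand of $A$, there is a heavy family of polygons $P\ni p$, long in direction $i$, with $P-\delta\subseteq A$. They lie in $F$. Restrict to a heavy subfamily with a common vertex $v\ne p$ that is furthest in direction $e$. The arcs from $p$ to $v$ are heavy. We claim that
\begin{equation}\label{e:depth}
v+te\text{ has depth at least }s/2+t\qquad(0\le t\le30s).
\end{equation}
Let $u$ be a vertex of such a $P$ furthest in direction $-e$. Use the center $u-\delta\in A$, so that we must bound $|\delta+(v-u)+te|$. If $|\delta|\le R/2$, the claim is clear. Otherwise $\delta_i\ge0.35R/d\ge140s$. Adding $v-u+te$ then lowers $|\delta_i|$ by at least $s+t$, and changes the other coordinates by at most $s/10$ in total. This proves \eqref{e:depth}.

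Put $h=\lfloor s/(100d)\rfloor$. From $v$, move in direction $e$ and then along each other axis, each time by a length in $[h,2h)$, to reach a point $g$ of the grid $h\Z^d$. Let $B$ be the smallest box with corners on this grid containing the polygons and this staircase. It lies within distance $3s$ of $p$, and $g$ is on its face in direction $e$. Continue from $g$ in direction $e$ for between $20s$ and $21s$, to a grid point $v_1$ of depth at least $20s$. Do the same at $p'$, obtaining $v',g',B',v_1'$.

\emph{Joining them.} Let $\tau=\min(1,3r/R)$. By convexity of the norm, the polygonal line through $v_1$, $(1-\tau)v_1$, $(1-\tau)v_1'$, $v_1'$ has depth at least $20s$ throughout. Its length is $O(r)$. If it enters the ball of radius $5s$ about $p$ or $p'$, that ball has depth at least $10s$, and we reroute the line along its boundary. Approximate the resulting curve by a path in $h\Z^d$, attach the stretches from $g$ and $g'$, and erase loops.

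We get a self-avoiding grid path of bounded length from $g$ to $g'$ that otherwise avoids $B\cup B'$. Together with the two staircases it is a route of gauge $h$, all of whose points have depth at least $s/4$. Every segment except the first is at distance at least $h$ from the polygons at $p$, and these polygons do not go beyond $v$ in direction $e$. The same holds at $p'$. Therefore the walks from Lemma~\ref{l:route} meet the two families of arcs only at $v$ and $v'$. Concatenate the three families.
\end{proof}

Two points or sets are \emph{near} if their $\ell^\infty$ distance is at most $1$.

\begin{lemma}\label{l:chain}
Let $F_1,\dots,F_m$ be cells with $m\le4$, each near the next. Let $a$ be near $F_1$ and $b$ near $F_m$. There is a heavy family of walks from $a$ to $b$, not necessarily self-avoiding, in each of which all but $C$ of the visits are to distinct points of $F_1\cup\dots\cup F_m$.
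\end{lemma}
\begin{proof}
Move from $a$ to a nearby $p\in F_1$. Let $O$ be the set of points near $F_2\cup\dots\cup F_m\cup\{b\}$. It meets $F_1$. If $p\notin O$, apply Lemma~\ref{l:hit} and travel inside $F'$ to a neighbor of $O$ by Lemma~\ref{l:two}. If the distance is less than $r_0$, use a fixed short path instead. In boundedly many more steps we reach $b$ or some $F_j$ with $j\ge2$. Continue by induction. The part inside $F'$ avoids all the later cells.
\end{proof}

\section{Polynomial algorithm for polygons}\label{s:poly}
We keep assumption (H) and the cells. Let $\W$ be the set of SAWs of diameter at most $L$. Their lengths are less than $V=(L+1)^d$.

A cell is \emph{free} for a placed walk $\eta$ if it is disjoint from $\eta$ or is a single point. Times $a,b$ of $\eta$ are \emph{linked} if there are free cells $F,F'$ such that $\eta(a)$ is near $F$, $F$ is near $F'$, and $F'$ is near $\eta(b)$. Let $\X$ be the set of walks in $\W$ whose two ends are linked.

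Equal times and consecutive times are linked. If $a<b$ are linked in $\eta\in\W$, then $\eta[a,b]\in\X$. A SAP of diameter at most $L$ with one edge removed is in $\X$. Membership in $\X$ can be decided in time $L^C$. Indeed, for each $R$ and each relevant translation we need only list the maximal connected $\Gamma$ whose cell avoids $\eta$.

The \emph{repeats} of a walk are its visits to previously visited vertices, not counting the final return of a closed walk. For bounded $k$,
\begin{equation}\label{e:repeat}
\begin{gathered}
\text{walks of diameter $O(L)$ with at most $k$ repeats have weight}\\
\text{at most $Q^C$ if they are closed, and at most $Q^C\chi(z)$ in general.}
\end{gathered}
\end{equation}
For $k=0$ this follows from (a). Otherwise, cut out the closed walk between two visits to one vertex. Both parts have fewer repeats, so induction applies.

\begin{lemma}\label{l:weight}
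We have $w(\X)\le Q^C$. For each nonempty word $\xi$, the sum of $w(\alpha)w(\gamma)$ is at most $Q^C$, taken over all $\alpha,\gamma$ such that $\alpha\xi\gamma\in\X$ and the ends of $\xi$ are linked in $\alpha\xi\gamma$.
\end{lemma}
\begin{proof}
Close each $\eta\in\X$ by Lemma~\ref{l:chain} and apply \eqref{e:repeat}. For the second claim, consider the two cells linking the ends of $\xi$ and the two linking the ends of $\alpha\xi\gamma$. If the first pair is disjoint from the second pair, close $\alpha$ and $\gamma$ into one walk through both pairs. Otherwise the two ends of $\alpha$ are joined by a chain of at most four free cells, and so are the two ends of $\gamma$. Then close $\alpha$ and $\gamma$ separately.
\end{proof}

The next lemma is the topological input. It says that triangles of links fill in every loop, as the Delaunay triangles of a point set do.

\begin{lemma}\label{l:fill}
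Let $\eta\in\W$, and let $g$ be an antisymmetric real function on its linked pairs of times. If $a<b$ are linked, then $g(a,b)-\sum_{a\le t<b}g(t,t+1)$ is a sum of at most $L^C$ terms
\[
\pm\big(g(i,k)-g(i,j)-g(j,k)\big),
\]
where $i<j<k$ are pairwise linked.
\end{lemma}
\begin{proof}
Call these terms defects. Start $\eta$ at the origin, identify times with vertices, and put
\[
\Omega=\eta\oplus\{-1,0,1\}^d\oplus K\oplus(-K).
\]
This is the union of the translates of $K$ that are near $\eta$. To each $y\in\Omega$ assign a free cell $F_y\ni y$ and a vertex $\tau(y)$ of $\eta$ near $F_y$. For $y\in\eta$, take $F_y=\{y\}$ and $\tau(y)=y$. Otherwise take a translate of $K$ through $y$ that is near $\eta$, and shrink it by Lemma~\ref{l:hit} if it meets $\eta$.

If $y$ and $y'$ are near, then $\tau(y)$ and $\tau(y')$ are linked, so we may put $G(y,y')=g(\tau(y),\tau(y'))$. The sum of $G$ around three pairwise near points is zero or a defect.

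The set $\Omega$ is a union of translates of $D_{4dL}$ with centers in $[-2L,2L]^d$, and one center is $0$. Let $\operatorname{clip}_k$ truncate every coordinate to $[-k,k]$. It maps $\Omega$ into itself: for $k\ge2L$ it moves a point toward the center of its ball, and for $k\le2L$ its image is in $D_{4dL}$. If $y,y'$ are near, their four images under $\operatorname{clip}_k$ and $\operatorname{clip}_{k-1}$ are pairwise near. Lowering $k$ to $0$ shows that the sum of $G$ around any loop of $O(L^d)$ successively near points of $\Omega$ is a sum of at most $L^C$ defects.

Let $F,F'$ link $a$ to $b$. Choose successively near points $y_0=a,y_1,\dots,y_m=b$ with $y_1,\dots,y_j\in F$ and $y_{j+1},\dots,y_{m-1}\in F'$. They lie in $\Omega$. By the previous paragraph, $\sum G(y_i,y_{i+1})$ equals $\sum_{a\le t<b}g(t,t+1)$ up to defects. For $1\le i\le j$, the cells $F,F_{y_i}$ link $a$ to $\tau(y_i)$. For $j\le i<m$, the cells $F_{y_i},F'$ link $\tau(y_i)$ to $b$. Telescoping from $a$ and from $b$, the sum therefore equals $g(a,\tau(y_j))+g(\tau(y_j),b)$ up to defects. This equals $g(a,b)$ up to one more.
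\end{proof}

Call $(\xi,\xi')$ a \emph{split} if $\xi,\xi',\xi\xi'\in\X$. Let $f:\X\to\mathbb R$ have $f(o)=0$. Apply Lemma~\ref{l:fill} to each $\eta\in\X$, with $g(a,b)=f(\eta[a,b])$ for $a\le b$. Then use Cauchy--Schwarz, and sum over the parts of $\eta$ outside each split by Lemma~\ref{l:weight}. This gives
\begin{equation}\label{e:add}
\sum_{\eta\in\X}w(\eta)f(\eta)^2\le Q^C\Big(\sum_{\text{splits}}w(\xi\xi')\big(f(\xi\xi')-f(\xi)-f(\xi')\big)^2+\sum_{|e|=1}f(e)^2\Big).
\end{equation}
Lemma~\ref{l:weight} remains true for the same $\X$ when the fugacity in the weights is lowered. Hence so does \eqref{e:add}.

\begin{proposition}\label{p:sampler}
Given the sets $S_{s,i}$, the law $\pi_\X$ proportional to $w$ on $\X$ can be sampled in time polynomial in $Q$, $\log(1/\eps)$ and the bit length of $z$.
\end{proposition}
\begin{proof}
Let $x_0=1/(4d)$ and $x_t=\min(z,(1+1/V)x_{t-1})$, until $x_T=z$. Thus $T=O(V)$. Let $\pi_t$ be proportional to $w_t(\eta)=x_t^{|\eta|}$ on $\X$. Then $\pi_t(o)\ge Q^{-C}$.

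\emph{Two words.} Define a Metropolis chain for $\pi_t\otimes\pi_{t-1}$ with two equally likely proposals. The first concatenates the two words and cuts the result after a uniformly random number of steps in $\{0,\dots,2V\}$. The second picks a random step $e$ and exchanges the values $o$ and $e$ of the first word. Impossible proposals, and those leaving $\X\times\X$, are rejected. Let $\E$ be the Dirichlet form. We claim that for some $\Lambda=Q^C$ and all functions $f,f'$,
\begin{equation}\label{e:pair}
\Var_{\pi_t}f\le\Lambda\,\E\big(f(\eta)+f'(\eta')\big).
\end{equation}
We may assume $f(o)=f'(o)=0$. For a split, the move $(\xi\xi',o)\to(\xi,\xi')$ has conductance at least $Q^{-C}w_t(\xi\xi')$. So $Q^C\E$ bounds
\[
\sum_{\text{splits}}w_t(\xi\xi')\big(f(\xi\xi')-f(\xi)-f'(\xi')\big)^2+\sum_ef(e)^2 .
\]
The terms with $\xi=o$ control $\sum w_t(f-f')^2$. Since $w_t(\X)\le Q^C$, we may replace $f'$ by $f$ in this display. Now \eqref{e:pair} follows from \eqref{e:add}.

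\emph{Replication.} Take $M=\lceil8\Lambda\rceil$ coordinates with law $\pi_t$ for each $t$, and call them tier $t$. The updates are the chain above on any two coordinates in adjacent tiers, and a refresh of any coordinate in tier $0$. A refresh proposes a word $\eta$ with probability $\frac12(4d)^{-|\eta|}$ and accepts it if $\eta\in\X$. Each update is reversible for the product law. Write $\E_{ij}$ and $\E_i$ for their Dirichlet forms.

Number the coordinates $X_1,X_2,\dots$ from tier $T$ down to tier $0$. Let $F=\sum_SF_S$ be the orthogonal (Hoeffding) decomposition of a function of them. Put $F_i=\sum_{\max S=i}F_S$. Let $H_{ij}$ be the sum of those $F_S$ for which the two largest elements of $S$ are $i<j$. Then
\[
\Var F=\sum_i\|F_i\|^2,\qquad \sum_{i<j}\|H_{ij}\|^2\le\Var F.
\]
Let $i$ be in tier $t\ge1$ and $j$ in tier $t-1$. For fixed $X_1,\dots,X_{i-1}$, the function $\mathbb E[F\mid X_1,\dots,X_i,X_j]-H_{ij}$ is $F_i$ plus a function of $X_j$. Conditional expectation does not increase $\E_{ij}$ here, and $\E_{ij}(H)\le2\|H\|^2$. So \eqref{e:pair} gives
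\[
\|F_i\|^2\le2\Lambda\E_{ij}(F)+4\Lambda\|H_{ij}\|^2 .
\]
For $i$ in tier $0$ we have $\|F_i\|^2\le2\E_i(F)$, because a refresh moves to $\eta$ with probability at least $\pi_0(\eta)/2$. Average over $j$ and sum over $i$. The terms $H_{ij}$ contribute at most $(4\Lambda/M)\Var F\le\frac12\Var F$, and can be absorbed.

Thus the lazy chain that applies a uniformly random update has spectral gap at least $Q^{-C}$. The state with all words empty has probability at least $Q^{-CM(T+1)}$. Starting there, $Q^C\log(1/\eps)$ steps suffice. Output $X_1$.
\end{proof}

A SAP of length $n$ gives $2n$ walks of length $n-1$. If a sample from $\pi_\X$ is such a walk, output its polygon with probability $z/(2n)$. Each SAP $P$ of diameter at most $L$ is then output with probability $\pi_\X(o)w(P)$, and $\pi_\X(o)\ge Q^{-C}$ can be estimated. So for any easily recognized family of such SAPs we can estimate its weight to within $\eps$ in polynomial time. If the family is heavy, we can also sample from it.

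It remains to check (H) and obtain the cells. We do both by the following \emph{scan}, which takes $z\le z_c$, $L$ and $Q$ as input. Go through the scales $s\le L/4$ in increasing order. At scale $s$, use Proposition~\ref{p:sampler} with $2s$ in place of $L$, which involves only scales up to $s/2$. Estimate $w(\T_s)$ to within $1/Q$. If the estimate is below $2/Q$, the scan \emph{stops at $s$}, and then $w(\T_s)<3/Q$. Otherwise $w(\T_s)\ge1/Q$, so we sample from $\T_s$ and apply Lemma~\ref{l:core}. If the scan never stops, it \emph{passes}, and we have the sampler for $L$.

Every stage reuses only the sets $S_{s,i}$ from earlier stages, so the scan takes polynomial time. Here and below, repetition makes the probability of any wrong estimate exponentially small, and we cap the running time in case one occurs.

\begin{proof}[Proof of Theorem~\ref{t:mu}]
Take $L$ large and $Q=\lceil12L^{C_0}\rceil$, and start with $z=1/(4d)$. If the scan stops at $s$, then $w(\T_s)$ is less than a quarter of its value at $z_c$, by Lemma~\ref{l:thin}. These polygons have length at most $V$, so $(1+1/V)z<z_c$. Replace $z$ by $(1+1/V)z$ and scan again.

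After $O(V)$ rounds the scan passes. Its last scale exceeds $L/8$, and polygons at that scale have length at least $L/4$. By (a), $1/Q\le(z/z_c)^{L/4}L^C$. Therefore
\begin{equation}\label{e:close}
(1-CL^{-1}\log L)\,z_c\le z\le z_c .
\end{equation}
Take $L=C\eps^{-2}$ and output $1/z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poly}]
Run the preceding algorithm with a diameter parameter that is a sufficiently large polynomial in $L/\eps$, or in $n/\eps$. By \eqref{e:close}, $z^{|P|}$ is within a factor $1\pm\eps$ of $\mu^{-|P|}$ for all the polygons concerned, and we have a sampler at $z$. The SAPs of diameter in $[L,2L]$ include $\T_L$, so they are heavy for $L\ge s_0$. Bounded $L$ is handled by enumeration. For the last claim, estimate $p_nz^n$ additively and divide by $z^n$.
\end{proof}

\section{Polynomial algorithm for walks}\label{s:walk}
We have no polynomial bound on the weight of walks with free ends. For all we know, a typical walk is wrapped in many layers around an endpoint, and most prefixes cannot be continued well. We therefore sort prefixes by a sampled guess at what comes next, and give each class comparable total weight.

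\subsection{Choosing the diameter}
Let $z\le(1-1/N)z_c$ and $\chi=\chi(z)$, and put $\pi(\omega)=w(\omega)/\chi$. By (a), $\sum nc_nz^n\le CN^2\chi$, and the walks longer than $L_1=\lceil CN^2\log(2/\eps)\rceil$ have probability at most $\eps$. Run the scan with $L_1$ and with $Q$ a large power of $N/\eps$. If it passes, put $L=L_1$. If it stops at $s$, put $L=2s$. Either way (H) holds and we have the sampler for $L$. We claim that
\begin{equation}\label{e:diam}
\pi(\W)\ge1-\eps .
\end{equation}

Only the second case needs proof. Lemma~\ref{l:thin} gives $\beta_t\le s^2(3/Q)^{1/C}$, where $t=\lfloor s/C_1\rfloor$. By Lemma~\ref{l:cut}, the $e_1$-bridges of span at least $t$ then have weight at most $4\mu t\beta_t$. Cut a walk outside $\W$ at a minimum and a maximum of a coordinate of largest extent. This gives such a bridge, up to symmetry, and two half-space walks. If $H$ is the weight of the walks in $x_1\ge0$, then joining two of them back to back by an edge shows $zH^2\le\sum nc_nz^n$. Hence $1-\pi(\W)\le CN^2t\beta_t\le\eps$ for large $Q$.

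From now on we discard the walks outside $\W$. We also treat samples from $\pi_\X$ as exact, since their error can be made exponentially small.

\subsection{Types}
A \emph{type} $\theta$ is a list of four words $u_0,u_1,u_2,u_3\in\W$, together with a flag that may mark it as \emph{terminal}. Put $W_1=u_0u_1$, $W_2=u_2u_3$ and $W=W_1W_2$. Types for which $W$ is not self-avoiding are discarded. Place $W$, and let $U_i$ be the union of the cells that are disjoint from $W$ and near $W_i$. For a nonterminal type, let
\begin{align*}
\A_\theta&=\{\alpha\in\W:\alpha W\text{ is self-avoiding and }\alpha\text{ avoids }U_2\},\\
\B_\theta&=\{\gamma\in\W:W\gamma\text{ is self-avoiding and }\gamma\text{ avoids }U_1\}.
\end{align*}
For a terminal type, drop the condition on $U_2$ and let $\B_\theta=\{o\}$. Membership in $\A_\theta$ is decidable in polynomial time.

By Lemma~\ref{l:hit}, every point off $W$ within $\ell^\infty$ distance $L$ of its start lies in $U_1\cup U_2$. Hence $\alpha W\gamma$ is self-avoiding whenever $\alpha\in\A_\theta$ and $\gamma\in\B_\theta$. With $Z_\theta=w(\A_\theta)\ge1$, it follows that
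\begin{equation}\label{e:sigma}
\sigma(\theta):=Z_\theta\,w(W)\,w(\B_\theta)/\chi\quad\text{satisfies}\quad\sum_\theta\sigma(\theta)\le Q^C .
\end{equation}

Now let $\omega\in\W$ have length $n$. Put $t_k=n$ for $k\le0$. As long as $t_k>0$, let $t_{k+1}<t_k$ be the earliest time linked to some time $\ge t_k$. A \emph{checkpoint of level $k\ge0$} is a time $a\in[t_{k+1},t_k]$ that is linked to some time $\ge t_k$. Its type has
\[
u_0=\omega[a,t_k],\qquad u_j=\omega[t_{k-j+1},t_{k-j}]\quad(j=1,2,3),
\]
and is terminal if $k\le3$. Each $u_j$ is an initial part of a subwalk whose ends are linked in $\omega$.

\begin{lemma}\label{l:check}
\emph{(i)} If $a$ is a checkpoint of type $\theta$ and $\omega=\alpha W\gamma$ with $|\alpha|=a$, then $\alpha\in\A_\theta$ and $\gamma\in\B_\theta$.

\emph{(ii)} There is a sequence of checkpoints from $0$ to $n$ in which consecutive terms are linked.
\end{lemma}
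\begin{proof}
(i) The terminal case is clear, so let $k\ge4$. No time before $a$ is linked to a time $\ge t_{k-1}$. Suppose a cell $F$ is disjoint from $W$, meets $\alpha$, and has a point $p$ near a vertex $b$ of $W_2$. Take a lattice path in $F$ from a vertex of $\alpha$ to $p$. Each point $x$ of this path lies in a free cell that is near a vertex of $F\cap(\alpha\cup\gamma)$: use $\{x\}$ if $x\in\omega$, and Lemma~\ref{l:hit} otherwise. Label $x$ by $\alpha$ or $\gamma$ accordingly. The first label is $\alpha$. Either the label changes along an edge, which links $\alpha$ to $\gamma$, or $p$ has label $\alpha$, which links $\alpha$ to $b$. Both are impossible, so $\alpha$ avoids $U_2$. No time $\le t_{k-1}$ is linked to a time $\ge t_{k-3}$, so the same argument shows that $\gamma$ avoids $U_1$.

(ii) Join two checkpoints of level $k$ when they are linked, and let $Y$ be the component of $t_{k+1}$. Suppose $t_k\notin Y$. For linked $a<b$, put $g(a,b)=1$ if $a<t_k\le b$ and $a\in Y$, and put $g(a,b)=0$ otherwise. Then $g(i,l)=g(i,j)+g(j,l)$ for all pairwise linked $i<j<l$. Also $g$ vanishes on consecutive times, since $t_k-1$ is in the component of $t_k$. Lemma~\ref{l:fill} gives $g=0$. This contradicts the definition of $t_{k+1}$. So $t_{k+1}$ is joined to $t_k$ for every $k$.
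\end{proof}

Let $\kappa$ be the law of the word obtained by sampling from $\pi_\X$ and keeping at most $k$ initial steps, with $k$ uniform in $\{0,\dots,V\}$. Let $q$ be the law of four independent samples from $\kappa$ and a fair flag. Write $\pi(\alpha)$ for the probability that the random walk is in $\W$ and begins with $\alpha$. This replaces the earlier meaning of $\pi$ only for words named as prefixes. We have $\sum_\alpha\pi(\alpha)\le V$. Let $J=\lceil Q^C/\eps\rceil$, with $C$ large enough that $J$ exceeds every factor $Q^C$ below.

Let $\tilde\pi(\alpha)$ be $1/\chi$ times the weight of the walks that begin with $\alpha$, have diameter at most $CL$, and have at most $C$ repeats. By \eqref{e:repeat}, $\sum_\alpha\tilde\pi(\alpha)\le Q^C$. Replacing a nonempty word $\xi$ by the walks of Lemma~\ref{l:chain} gives
\begin{equation}\label{e:short}
\Pr(\omega\text{ begins with }\alpha\xi,\text{ and the ends of $\xi$ are linked in }\omega)\le Q^Cw(\xi)\tilde\pi(\alpha).
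\end{equation}

Call $\theta$ \emph{suitable} for a prefix $\alpha$ if $\alpha\in\A_\theta$ and $w(\alpha)/Z_\theta\ge J^{-16}\pi(\alpha)$.

\begin{lemma}\label{l:typical}
There is a set $\mathcal G\subseteq\W$ of probability at least $1-2\eps$ with the following property. If $\alpha$ is the prefix of some $\omega\in\mathcal G$ up to a checkpoint, then $\tilde\pi(\alpha)\le J\pi(\alpha)$, and the types suitable for $\alpha$ have $q$-measure at least $J^{-14}$.
\end{lemma}
\begin{proof}
We use one observation repeatedly. Suppose walks have certain features $x$, and $\Pr(x)$ is the probability of having $x$. Let $\psi$ be a measure on features of total mass at most $Q^C$. By a union bound, outside an event of probability $Q^C/J$, every feature of the walk satisfies $\psi(x)\le J\Pr(x)$.

First, we may assume that $\tilde\pi(\alpha)\le J\pi(\alpha)$ for every prefix. Next consider the feature $(\alpha,u)$ that $\omega$ begins with $\alpha u$, where $u$ is a nonempty initial part of a subwalk with linked ends. Summing \eqref{e:short} over the $\xi\in\X$ that begin with $u$ bounds its probability by $Q^C\kappa(u)\tilde\pi(\alpha)$. Taking $\psi(\alpha,u)=\pi(\alpha u)$, we may assume that
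\[
\pi(\alpha u)\le J^3\kappa(u)\pi(\alpha)
\]
for all such features. This also holds for empty $u$.

Let $\pi'$ be $\pi$ restricted to the remaining walks. Consider the feature $(\alpha,\theta)$ of having a checkpoint with prefix $\alpha$ and type $\theta$. Four uses of the last inequality, and Lemma~\ref{l:check}(i), give respectively
\begin{equation}\label{e:two}
\pi'(\alpha,\theta)\le J^{13}\pi(\alpha)q(\theta),\qquad \pi'(\alpha,\theta)\le\sigma(\theta)w(\alpha)/Z_\theta .
\end{equation}
Summing the first bound over $\alpha$, the feature $\theta$ has $\pi'(\theta)\le J^{14}q(\theta)$. Apply the observation twice more, to $\pi'$, using \eqref{e:sigma}. We may assume that every checkpoint has $\sigma(\theta)\le J\pi'(\theta)$ and $\pi(\alpha)q(\theta)\le J\pi'(\alpha,\theta)$. Then
\[
\pi(\alpha)q(\theta)\le J\sigma(\theta)w(\alpha)/Z_\theta\le J^{16}q(\theta)w(\alpha)/Z_\theta ,
\]
so $\theta$ is suitable for $\alpha$.

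Finally, consider the remaining walks with a checkpoint prefix whose suitable types have $q$-measure less than $J^{-14}$. By \eqref{e:two}, they have probability at most $\sum_\alpha J^{13}J^{-14}\pi(\alpha)\le V/J$. Remove them too, and use \eqref{e:diam}.
\end{proof}

\subsection{The chain}
Draw $J^{15}$ independent types from $q$. There are at most $(2d)^V$ prefixes. So, except with probability $(2d)^Ve^{-J}$, every prefix in Lemma~\ref{l:typical} has a suitable type in the list. Let $\A_0=\{o\}$ and $\A_1=\W$, and let $\A_2,\dots,\A_{M-1}$ be the classes of the listed types that are not discarded. We maintain numbers $1\le\hat Z_j\le w(\A_j)$, all initially $1$. Put
\[
\phi(\alpha)=\sum_{j:\,\alpha\in\A_j}1/\hat Z_j,\qquad m(\alpha)=w(\alpha)\phi(\alpha).
\]
Then $m(\alpha)\ge J^{-16}\pi(\alpha)$ for every prefix in Lemma~\ref{l:typical}.

From a state $\alpha\in\W$, draw $\xi$ from $\pi_\X$ and $k$ uniformly from $\{1,\dots,V\}$. If $|\xi|=k$, propose to append $\xi$. If $\xi=o$ and the last $k$ steps of $\alpha$ form a word in $\X$, propose to delete them. Accept a proposal $\alpha'\in\W$ with probability $\min(1,\phi(\alpha')/\phi(\alpha))$. This chain $P$ is reversible for $m$. The edge between $\alpha$ and $\alpha\xi$ has conductance
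\[
\frac{\pi_\X(o)}V\min\big(w(\xi)m(\alpha),\,m(\alpha\xi)\big).
\]
Let $\E$ be the Dirichlet form with these conductances.

Lemma~\ref{l:check}(ii) gives a path of at most $V$ edges from $o$ to each $\omega\in\mathcal G$, through prefixes that end at checkpoints. By \eqref{e:short}, the walks whose paths use a given edge have probability at most
\[
\min\big(Jw(\xi)\tilde\pi(\alpha),\,\pi(\alpha\xi)\big),
\]
which is at most $J^{19}$ times its conductance. By Cauchy--Schwarz, every function $h$ satisfies
\begin{equation}\label{e:flow}
\sum_{\omega\in\mathcal G}\frac{w(\omega)}\chi\big(h(o)-h(\omega)\big)^2\le J^{20}\E(h).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:walk}]
A \emph{run} starts at $o$ and halts before each step with probability $\zeta=J^{-38}$. Let $u(\alpha)m(\alpha)$ be the law of its final state. By reversibility,
\[
u(\alpha)=\frac{\zeta}{m(o)}\sum_{t\ge0}(1-\zeta)^tP^t(\alpha,o).
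\]
Stopping at the first visit to $o$ shows that $u(\alpha)\le u(o)$. We also have $\zeta u+(1-\zeta)(I-P)u=\zeta\mathbf 1_o/m(o)$. Pairing this with $u$ gives $(1-\zeta)\E(u)\le\zeta u(o)$. So $h=u/u(o)$ satisfies
\begin{equation}\label{e:energy}
0\le h\le1,\qquad h(o)=1,\qquad \E(h)\le2\zeta/u(o).
\end{equation}

At the end of a run, give the final state $\alpha$ a label $j$ with $\alpha\in\A_j$, with probability proportional to $1/\hat Z_j$. The pair $(\alpha,j)$ occurs with probability $u(o)h(\alpha)w(\alpha)/\hat Z_j$. If $r_j$ is the probability of label $j$, then
\[
r_0=u(o),\qquad r_j\le r_0\,w(\A_j)/\hat Z_j .
\]
Estimate all $r_j$ to within $1/(100M)$. If the estimate of $r_0$ is below $1/(4M)$, the most frequent label $j$ has $r_j>2r_0$. We may then double $\hat Z_j$ and start again. Since $w(\A_j)\le(2d)^V$, this happens $O(MV)$ times. At the end, $u(o)\ge1/(5M)$.

Now \eqref{e:flow} and \eqref{e:energy} bound the left side of \eqref{e:flow} by $J^{-2}$. Extend $h$ by zero outside $\W$. Then, summing over all SAWs,
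\[
\sum_\omega\frac{w(\omega)}\chi\big(1-h(\omega)\big)\le2\eps+J^{-1}\le3\eps .
\]
So the final state, conditioned on label $1$, is within $O(\eps)$ of the required law. Also
\[
(1-3\eps)\chi\le\hat Z_1r_1/r_0\le\chi .
\]
Since $\hat Z_1\le\chi$, both $r_0$ and $r_1$ are at least of order $1/M$. Polynomially many runs therefore give the sample and the estimate. Finally, rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:length}]
Assume $n$ is large. For each $2\le N\le n$, use Theorem~\ref{t:mu} to find a rational $z\in[(1-1/n)z_N,z_N]$. For the best $N$, the law in Theorem~\ref{t:walk} gives length $n$ probability at least $1/(4\rho_n)$. Run that algorithm for all these $z$, with error parameter $\eps'=\frac12,\frac14,\dots$, until length $n$ has estimated probability at least $C\eps'/\eps$ for one of them. Rejection then gives the sample. The estimated probability times $\chi(z)/z^n$ gives $c_n$.

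Let $a_k=c_k\mu^{-k}\ge1$. If $a_k$ is bounded, taking $N=n$ gives $\rho_n=O(n)$. Otherwise let $n$ maximize $a_ke^{-k/N}$ over $k$, so that $n\to\infty$ as $N\to\infty$. With $N'=\min(N,n)$, the term $a_ne^{-n/N'}$ is within a factor $e$ of the largest term of $\chi(z_{N'})$. By (a), $\chi(z_{N'})$ is $O(n^2)$ times its largest term.
\end{proof}

\section{Optimization considerations}\label{s:opt}
The exponents in our runtimes depend only on $d$ and can be read off from the proofs, but they are enormous. The algorithms as stated will not compete with series analysis or with the usual Monte Carlo methods. Much of the loss comes from Lemma~\ref{l:two}, which spends a polynomial factor on each segment of a route.

The main theoretical gap is a polynomial runtime at every prescribed length. Closing a link changes the length of a walk, so our comparisons are between weighted sums over lengths. To close the gap for walks, it would be enough to show that $\rho_n$ is polynomially bounded. This is a regularity statement about $c_n$, and it does not require $c_n/\mu^n$ to be polynomial. For polygons, it would be enough to show that $p_n\ge n^{-C}\mu^n$ for every even $n\ge4$. We prove neither statement.

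\end{document}
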